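\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\HH}{\mathsf H}
\newcommand{\DB}[1]{\underline{\Omega}^0_{#1}}
\DeclareMathOperator{\Spec}{Spec}
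\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GSp}{GSp}

\title[Ordinarity, coniveau and $F$-nilpotence]{The ordinarity conjecture, coniveau and $F$-nilpotent singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Several conjectures comparing singularities in characteristic zero with $F$-singularities are known to follow from the weak ordinarity conjecture. We show that Grothendieck's generalized Tate conjecture over number fields implies that conjecture, and even the full Bloch--Kato ordinarity conjecture. We also prove a converse modulo the generalized Hodge conjecture. Finally, we prove unconditionally that the seemingly weaker conjecture of Srinivas and Takagi on $F$-nilpotent singularities is equivalent to the weak ordinarity conjecture. For this we construct isolated Du Bois singularities on which Frobenius detects the vanishing of a Hasse--Witt determinant.
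\end{abstract}

\maketitle

\section{Introduction}

Musta\c{t}\u{a} and Srinivas \cite{MS11}, and then Bhatt, Schwede and Takagi \cite{BST}, showed that basic questions about the reduction of singularities modulo $p$ are governed by one arithmetic statement about smooth projective varieties. In this paper we locate that statement among the standard conjectures on algebraic cycles, and we show that it is implied by a much weaker looking one.

Let $V$ be a smooth projective variety over a field $k$ of characteristic zero. Choose a model of $V$ over a finitely generated $\Z$-subalgebra $A\subseteq k$, and write $V_s$ for its fiber over a closed point $s\in\Spec A$.

\begin{conjecture}[The ordinarity conjecture]\label{conj.ord}
The closed points $s$ for which $V_s$ is ordinary in the sense of \cite{BK} are dense in $\Spec A$.
\end{conjecture}

\begin{conjecture}[The weak ordinarity conjecture, \cite{MS11}]\label{conj.weak}
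The closed points $s$ for which Frobenius is bijective on $H^{\dim V}(V_s,\cO_{V_s})$ are dense in $\Spec A$.
\end{conjecture}

The first conjecture implies the second. They hold for abelian surfaces \cite{Og}, but both are open already for curves of genus three. By \cite[Theorems A and B]{BST}, Conjecture \ref{conj.weak} is equivalent to the expected comparison between multiplier ideals and test ideals. It is also equivalent to the assertion that Du Bois singularities have dense $F$-injective type. By \cite{Ta}, it implies that log canonical singularities have dense $F$-pure type.

We next recall a conjecture of Grothendieck. Let $X$ be smooth and projective over a number field $K$. Write $N^cH^i(X_{\overline K},\Q_\ell)$ for the space of classes that vanish off some closed subset of codimension at least $c$. Let $q_v$ be the order of the residue field at a prime $v$ of $K$.

\begin{conjecture}[The generalized Tate conjecture, {\cite[\S10]{Gr68}}]\label{conj.tate}
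Let $W\subseteq H^i(X_{\overline K},\Q_\ell)$ be a Galois-stable subspace. Suppose that, for all but finitely many $v$, each eigenvalue of the geometric Frobenius at $v$ on $W$ is $q_v^c$ times an algebraic integer. Then $W\subseteq N^cH^i(X_{\overline K},\Q_\ell)$.
\end{conjecture}

Fix an embedding $\overline K\subseteq\C$. By the \emph{rational case} of Conjecture \ref{conj.tate} we mean the case in which $W$ is the $\Q_\ell$-span of a sub-Hodge structure of $H^i(X(\C),\Q)$.

\begin{theoremA}[Theorem \ref{thm.tate}]
The rational case of Conjecture \ref{conj.tate} implies Conjecture \ref{conj.ord}. Hence it implies Conjecture \ref{conj.weak} and all the statements about singularities mentioned above.
\end{theoremA}

In the opposite direction, the conjectures on singularities supply exactly what is needed to pass from the generalized Hodge conjecture to the rational case of the generalized Tate conjecture.

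\begin{theoremB}[Theorem \ref{thm.converse}]
Assume the generalized Hodge conjecture. Then Conjecture \ref{conj.ord}, Conjecture \ref{conj.weak} and the rational case of Conjecture \ref{conj.tate} are equivalent.
\end{theoremB}

For an abelian variety with full symplectic Galois image we obtain such an equivalence with no hypothesis; see Corollary \ref{cor.abelian}.

Our other results concern $F$-nilpotent singularities, whose definition is recalled in Definition \ref{def.Fnil}.

\begin{conjecture}[Srinivas--Takagi, \cite{ST}]\label{conj.ST}
A normal isolated singularity $x\in X$ over $\C$ of dimension at least two has $F$-nilpotent type if and only if $\Gr_F^0H^i_{\{x\}}(X^{\mathrm{an}},\C)=0$ for all $i$.
\end{conjecture}

Srinivas and Takagi proved this in dimension at most three; see \cite{DW} for work on non-isolated singularities. Conjecture \ref{conj.ST} follows from Conjecture \ref{conj.weak}, and it appears to ask for much less. It requires one non-nilpotent class in one cohomology group, where Conjecture \ref{conj.weak} requires bijectivity. Nevertheless the two conjectures, taken in all dimensions, are the same.

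\begin{theoremC}[Theorem \ref{thm.ST}]
Conjecture \ref{conj.ST} holds if and only if Conjecture \ref{conj.weak} holds.
\end{theoremC}

The reason is the following construction.

\begin{theoremD}[Theorem \ref{thm.sing}]
Let $V$ be a smooth complex projective variety of dimension $n\geq1$, and let $D$ be a smooth ample divisor with $H^n(V,\cO_V(-D))\neq0$. There is a normal isolated Du Bois singularity $x\in X$ with
\[
\sum_i\dim\Gr_F^0H^i_{\{x\}}(X^{\mathrm{an}},\C)=1
\]
such that the following holds for general closed points $s$.
\begin{itemize}
\item If Frobenius is bijective on $H^n(V_s,\cO_{V_s}(-D_s))$, then $x_s\in X_s$ is $F$-injective and not $F$-nilpotent.
\item Otherwise, $x_s\in X_s$ is $F$-nilpotent and not $F$-injective.
\end{itemize}
\end{theoremD}

We do not prove any of Conjectures \ref{conj.ord}--\ref{conj.ST} outright. Our results are implications and equivalences among them, together with the construction in Theorem D.

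Theorem A rests on the observation that a failure of ordinarity raises a Newton slope by an amount bounded below independently of the prime. A fixed tensor power then turns this into divisibility by a whole extra power of $q_v$. The closest earlier idea known to us is Ekedahl's theorem that a variety with Hodge--Witt square is ordinary \cite{Ek}, which Joshi applied to reduction modulo primes \cite{Jo}. The proof of Theorem D uses the parallel between $\Gr_F^0$ and the small-slope part of compactly supported cohomology, in the spirit of \cite{BBE}. It also uses Koll\'ar's method of constructing singularities with prescribed exceptional divisor \cite{Ko}.

\section{Preliminaries}

Whenever finitely many objects in characteristic zero are given, we spread them out together over a finitely generated $\Z$-subalgebra $A$ of the ground field. A statement holds for \emph{general} $s$ if it holds at all closed points of a nonempty open subset of $\Spec A$. All the properties we consider are insensitive to finite extension of the residue field. By Chevalley's theorem, whether they hold for general $s$, or for a dense set of $s$, is therefore independent of the model. In particular, it suffices to prove Conjecture \ref{conj.weak} over $\C$. We refer to \cite[Section 2]{MS11} and \cite[Section 2]{BST} for details.

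\begin{definition}[\cite{ST}]\label{def.Fnil}
Let $(R,\fm)$ be a $d$-dimensional excellent normal local ring of characteristic $p>0$. Put $M^i(R)=H^i_\fm(R)$ for $i<d$, and let $M^d(R)$ be the tight closure of zero in $H^d_\fm(R)$. The ring $R$ is \emph{$F$-nilpotent} if Frobenius acts nilpotently on every $M^i(R)$. A singularity $x\in X$ in characteristic zero has \emph{$F$-nilpotent type} if $\cO_{X_s,x_s}$ is $F$-nilpotent for general $s$.
\end{definition}

The kernel of Frobenius on $H^d_\fm(R)$ lies in $M^d(R)$. Thus $R$ is $F$-injective exactly when Frobenius is injective on every $M^i(R)$.

The next lemma is essentially contained in \cite{ST}. We include its proof.

\begin{lemma}\label{lem.criterion}
Let $X$ be a normal affine complex variety of dimension $d\geq2$ that is smooth away from a point $x$. Let $\pi\colon Y\to X$ be a log resolution that is an isomorphism away from $x$, and put $E=\pi^{-1}(x)_{\mathrm{red}}$.
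\begin{itemize}
\item[(i)] We have $\Gr_F^0H^{i+1}_{\{x\}}(X^{\mathrm{an}},\C)\cong H^i(E,\cO_E)$ for $i\geq1$. The left side vanishes for $i\leq0$.
\item[(ii)] For general $s$ and $1\leq i\leq d-1$, there is a Frobenius-equivariant isomorphism $M^{i+1}(\cO_{X_s,x_s})\cong H^i(Y_s,\cO_{Y_s})$. Also $M^0=M^1=0$.
\item[(iii)] For general $s$, the ring $\cO_{X_s,x_s}$ is $F$-nilpotent if and only if Frobenius is nilpotent on $H^i(E_s,\cO_{E_s})$ for every $i\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \cite{St}, there is an exact sequence of mixed Hodge structures
\[
H^i_E(Y)\to\widetilde H^i(E)\to H^{i+1}_{\{x\}}(X)\to H^{i+1}_E(Y),
\]
and $H^i_E(Y)\cong H^{2d-i}(E)^\vee(-d)$. Since $\dim E=d-1$, we get $\Gr_F^0H^i_E(Y)=0$. The claim follows because $E$ is connected and $\Gr_F^0H^i(E)=H^i(E,\cO_E)$.

(ii) Put $R=\cO_{X_s,x_s}$. Normality gives $M^0=M^1=0$. Grauert--Riemenschneider vanishing persists for general $s$, so duality gives $H^i_{E_s}(Y_s,\cO_{Y_s})=0$ for $i<d$. Apply local cohomology to $\cO_{X_s}\to R\pi_{s*}\cO_{Y_s}$, whose cone is supported at $x_s$. We obtain
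\[
H^i(Y_s,\cO_{Y_s})\cong\ker\bigl(H^{i+1}_\fm(R)\to H^{i+1}_{E_s}(Y_s,\cO_{Y_s})\bigr)
\qquad(1\leq i\leq d-1).
\]
For $i<d-1$ this kernel is all of $H^{i+1}_\fm(R)$. For $i=d-1$ and general $s$ it is the tight closure of zero, by the theorem of Hara and Mehta--Srinivas \cite{Ha,MS97}. (This is the Matlis dual of the equality $\tau(\omega_{X_s})=\pi_{s*}\omega_{Y_s}$ recalled in \cite[Proposition 2.11]{BST}.)

(iii) Frobenius is nilpotent on a finite-dimensional space exactly when the direct limit along Frobenius is zero. For $i\geq1$, the spaces $H^i(Y_s,\cO_{Y_s})$ and $H^i(E_s,\cO_{E_s})$ have the same direct limit, by \cite[Lemma 3.9]{BST}. Now use (ii).
\end{proof}

We will carry out the same computation in both characteristics, so we give it a common notation.

\begin{definition}
For a quasi-projective scheme $Z$ over $\C$, put $\HH^i(Z)=\Gr_F^0H^i_c(Z^{\mathrm{an}},\C)$. For a quasi-projective scheme $Z$ over a finite field $\kappa$ of characteristic $p$, put $\HH^i(Z)=H^i_c(Z_{\overline\kappa},\F_p)$, using \'etale cohomology.
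\end{definition}

\begin{lemma}\label{lem.H}
In either characteristic, the following hold.
\begin{itemize}
\item[(i)] A closed subscheme $Z'\subseteq Z$ gives a long exact sequence
\[
\cdots\to\HH^i(Z\setminus Z')\to\HH^i(Z)\to\HH^i(Z')\to\HH^{i+1}(Z\setminus Z')\to\cdots.
\]
\item[(ii)] We have $\HH^*(Z\times Z')\cong\HH^*(Z)\otimes\HH^*(Z')$, with the usual sign rule for exchanging factors.
\item[(iii)] If a finite group $G$, of order invertible in the ground field, acts on $Z$, then $\HH^*(Z/G)=\HH^*(Z)^G$.
\item[(iv)] Let $P$ be smooth and projective, and let $E$ be a reduced simple normal crossings divisor, possibly empty. Let $(Z,\mathcal F)$ be either $(P\setminus E,\cO_P(-E))$ or $(E,\cO_E)$. In characteristic zero, $\HH^i(Z)\cong H^i(P,\mathcal F)$. In characteristic $p$, the dimension of $\HH^i(Z)$ is the rank of a high power of Frobenius on $H^i(P,\mathcal F)$.
\end{itemize}
In particular, $\HH^*(\A^N)=0$ for $N\geq1$, and $\HH^*(\mathbb G_m)$ is one-dimensional and lies in degree one.
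\end{lemma}

\begin{proof}
Statements (i)--(iii) are standard for compactly supported cohomology, and $\Gr_F^0$ is an exact tensor functor on mixed Hodge structures. In characteristic zero, (iv) is the usual description of $\Gr_F^0$; see \cite{De74b,DuB}.

In characteristic $p$, use the Artin--Schreier sequences of \'etale sheaves
\[
0\to j_!\F_p\to\cO_P(-E)\xrightarrow{1-F}\cO_P(-E)\to0,
\qquad
0\to\F_p\to\cO_E\xrightarrow{1-F}\cO_E\to0,
\]
where $j$ is the inclusion of $P\setminus E$. For a $p$-linear operator $F$ on a finite-dimensional $\overline\kappa$-vector space, $1-F$ is surjective. The $\F_p$-dimension of its kernel is the rank of a high power of $F$. This proves (iv).

Applying (iv) to a point of $\mathbb P^1$ gives $\HH^*(\A^1)=0$. The last assertions follow from (i) and (ii).
\end{proof}

We finish by collecting the facts we need about Newton polygons. Let $X$ be smooth and projective over a number field $K$, and put $b_i=\dim H^i(X(\C),\Q)$. Let
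\[
\mu_{i,1}\leq\dots\leq\mu_{i,b_i}
\]
be the Hodge slopes, in which the integer $a$ occurs $h^{a,i-a}$ times. For a prime $v$ of good reduction, let $\lambda_{i,1}(v)\leq\dots\leq\lambda_{i,b_i}(v)$ be the slopes of $H^i_{\mathrm{crys}}(X_v)$.

\begin{theorem}\label{thm.slopes}
The following hold for all but finitely many $v$.
\begin{itemize}
\item[(i)] The eigenvalues $\alpha$ of the geometric Frobenius on $H^i(X_{\overline K},\Q_\ell)$ are algebraic integers. For every valuation $w$ of $\overline\Q$ above the residue characteristic of $v$, the numbers $w(\alpha)/w(q_v)$ are the $\lambda_{i,j}(v)$ \cite{De74a,KM}.
\item[(ii)] A slope of multiplicity $e$ lies in $\frac1e\Z$ (Dieudonn\'e--Manin).
\item[(iii)] We have $\sum_{j\leq d}\lambda_{i,j}(v)\geq\sum_{j\leq d}\mu_{i,j}$ for all $i$ and $d$ \cite{Ma}.
\item[(iv)] The variety $X_v$ is ordinary if and only if all the inequalities in \textup{(iii)} are equalities \cite[Proposition 7.3]{BK}.
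\end{itemize}
\end{theorem}

The torsion-freeness hypotheses in \cite{Ma,BK} hold after discarding finitely many primes. Indeed, the Hodge and de Rham cohomology groups of a smooth model are free away from finitely many primes.

\section{Ordinarity versus coniveau}

The \emph{Hodge coniveau} of a nonzero rational Hodge structure $W$ is the largest $c$ such that $F^cW_\C=W_\C$. Write $W_\ell=W\otimes\Q_\ell$.

We use some standard facts about the filtration $N^\bullet$. It is compatible with the comparison between Betti and $\ell$-adic cohomology, and it does not change on passing from $\overline K$ to $\C$. By \cite[Corollaire 8.2.8]{De74b}, $N^cH^i(X)$ is the image of a Gysin map
\[
H^{i-2c}(Y)(-c)\to H^i(X),
\]
where $Y$ is smooth and projective, possibly disconnected. Thus a nonzero sub-Hodge structure of $N^cH^i(X)$ has Hodge coniveau at least $c$. The \emph{generalized Hodge conjecture} \cite{Gr69} is the converse assertion, and it contains the usual Hodge conjecture.

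The main step is to express non-ordinarity as divisibility on one fixed subspace.

\begin{proposition}\label{prop.detect}
Let $X$ be a smooth projective variety over a number field $K$. There are integers $m$ and $N$, and a nonzero sub-Hodge structure $W\subseteq H^N(X^m(\C),\Q)$ with $W_\ell$ Galois-stable, that have the following property. Let $c$ be the Hodge coniveau of $W$. For all but finitely many $v$, these conditions are equivalent:
\begin{itemize}
\item[(a)] $X_v$ is not ordinary.
\item[(b)] Every eigenvalue of the geometric Frobenius at $v$ on $W_\ell$ is $q_v^{c+1}$ times an algebraic integer.
\end{itemize}
\end{proposition}

\begin{proof}
Put $r=(\max_i b_i)!$ and define
\[
W=\Bigl(\bigotimes_i\ \bigotimes_{d=1}^{b_i}\ \bigwedge\nolimits^{d}H^i(X(\C),\Q)\Bigr)^{\otimes r}.
\]
Regard each exterior power as the space of alternating tensors. The K\"unneth formula then embeds $W$ in one cohomology group of a power of $X$. The same construction in $\ell$-adic cohomology shows that $W_\ell$ is Galois-stable. The Hodge coniveau of $W$ is
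\[
c=r\sum_i\sum_{d=1}^{b_i}\sum_{j\leq d}\mu_{i,j}.
\]

Let $v$ be as in Theorem \ref{thm.slopes}, with residue characteristic $p$. The Frobenius eigenvalues $\beta$ on $W_\ell$ are products of eigenvalues on the groups $H^i$. By part (i) of that theorem, for \emph{every} valuation $w$ above $p$, the least of the numbers $w(\beta)/w(q_v)$ is
\[
c(v)=r\sum_i\sum_{d=1}^{b_i}\sum_{j\leq d}\lambda_{i,j}(v).
\]
By part (ii) and our choice of $r$, this number is an integer. By parts (iii) and (iv), we have $c(v)\geq c$, with equality exactly when $X_v$ is ordinary.

If $X_v$ is ordinary, then $c(v)=c$ and (b) fails. If $X_v$ is not ordinary, then $c(v)\geq c+1$. Hence each $\beta/q_v^{c+1}$ is integral at every place above $p$. It is integral at the other finite places because $\beta$ is an algebraic integer and $q_v$ is a unit there. So (b) holds.
\end{proof}

\begin{theorem}\label{thm.tate}
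Let $X$ be a smooth projective variety over a number field $K$. If the rational case of Conjecture \ref{conj.tate} holds for the powers of $X$, for one prime $\ell$, then $X$ has infinitely many primes of ordinary reduction.

Consequently, the rational case of Conjecture \ref{conj.tate} implies Conjecture \ref{conj.ord} over every field of characteristic zero.
\end{theorem}

\begin{proof}
Suppose that $X$ has only finitely many ordinary primes, and take $W$ and $c$ from Proposition \ref{prop.detect}. Then condition (b) holds for all but finitely many $v$. Conjecture \ref{conj.tate} gives $W\subseteq N^{c+1}H^N(X^m)$. This is impossible, since $W$ has Hodge coniveau $c$.

Now let $V_A$ be a model of an arbitrary smooth projective variety in characteristic zero. We must find a closed point with ordinary fiber in any given nonempty open subset of $\Spec A$. After localizing $A$, we may assume that this subset is all of $\Spec A$ and that $V_A$ is smooth and projective over $A$. A maximal ideal of $A\otimes\Q$ gives a homomorphism $A\to\cO_K[1/a]$, for some number field $K$ and integer $a>0$.

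By the first part, $V_A\otimes_AK$ has an ordinary prime $v\nmid a$. The kernel of $A\to\kappa(v)$ is a closed point $s$, and $V_s\otimes\kappa(v)$ is ordinary. Hence $V_s$ is ordinary.
\end{proof}

\begin{remark}
The proof uses only a numerical consequence of Conjecture \ref{conj.tate}, namely that divisibility by $q_v^c$ at almost all primes forces Hodge coniveau at least $c$. By Proposition \ref{prop.detect}, this consequence for the single space $W$ is \emph{equivalent} to $X$ having infinitely many ordinary primes.
\end{remark}

We turn to the converse.

\begin{theorem}\label{thm.converse}
Assume the generalized Hodge conjecture. Then Conjecture \ref{conj.ord}, Conjecture \ref{conj.weak} and the rational case of Conjecture \ref{conj.tate} are equivalent.
\end{theorem}

\begin{proof}
Conjecture \ref{conj.ord} implies Conjecture \ref{conj.weak} by \cite[Remark 5.1]{MS11}. In view of Theorem \ref{thm.tate}, it remains to deduce the rational case of Conjecture \ref{conj.tate} from Conjecture \ref{conj.weak}.

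Let $W\subseteq H^i(X(\C),\Q)$ be a nonzero sub-Hodge structure of Hodge coniveau $c$, with $W_\ell$ Galois-stable. The generalized Hodge conjecture gives $W\subseteq N^cH^i(X)$. It therefore suffices to find infinitely many $v$ at which some Frobenius eigenvalue on $W_\ell$ is not divisible by $q_v^{c+1}$. We may replace $K$ by a finite extension in doing so.

Write $N^cH^i(X)$ as the image of a Gysin map from $H^j(Y)(-c)$, where $j=i-2c$ and $Y$ is defined over $\overline K$. Polarizable Hodge structures are semisimple. So there is a direct summand $W'$ of $H^j(Y(\C),\Q)$ that the Gysin map carries isomorphically onto $W(c)$. By the Hodge conjecture, a projector $e$ onto $W'$ is induced by an algebraic cycle with rational coefficients. After enlarging $K$, we may assume that $Y$, its components, the map $Y\to X$ and this cycle are defined over $K$. Then $W'_\ell\cong W_\ell(c)$ as Galois representations. Moreover, $\Gr_F^0W'_\C\neq0$ by the definition of $c$.

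For almost all $v$, the cycle acts on the free module $H^j_{\mathrm{crys}}(Y_v)$ as an idempotent commuting with Frobenius. Its reduction modulo $p$ preserves the Hodge filtration on $H^j_{\mathrm{dR}}(Y_v)$. We thus have a Frobenius-equivariant surjection
\[
eH^j_{\mathrm{crys}}(Y_v)\twoheadrightarrow eH^j(Y_v,\cO_{Y_v}),
\]
and its target is nonzero for almost all $v$.

Conjecture \ref{conj.weak} implies that Frobenius is bijective on $H^j(Y_v,\cO_{Y_v})$ for infinitely many $v$, by \cite[Remark 1.2 and Lemma 4.3]{BST}. For almost all such $v$, Frobenius is not topologically nilpotent on $eH^j_{\mathrm{crys}}(Y_v)$. Hence its linearization has an eigenvalue that is a $p$-adic unit.

By \cite[Theorem 2]{KM}, an algebraic correspondence over a finite field has the same characteristic polynomial on crystalline and on $\ell$-adic $H^j$. Apply this to the composite of $e$ with Frobenius. We find an eigenvalue on $W'_\ell$ that is a unit at a place above $p$. The corresponding eigenvalue on $W_\ell$ is not divisible by $q_v^{c+1}$.
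\end{proof}

Where the generalized Hodge conjecture is known, one can expect an unconditional equivalence. Here is the basic example.

\begin{corollary}\label{cor.abelian}
Let $B$ be a $g$-dimensional abelian variety over a number field $K$. Suppose that the Galois image on $H^1(B_{\overline K},\Q_\ell)$ is Zariski dense in $\GSp_{2g}$. Then $B$ has infinitely many ordinary primes if and only if Conjecture \ref{conj.tate} holds, for this $\ell$, for all powers of $B$.
\end{corollary}

\begin{proof}
One direction is Theorem \ref{thm.tate}. Conversely, suppose that $B$ has infinitely many ordinary primes. Let $W\subseteq H^i(B^m_{\overline K},\Q_\ell)$ satisfy the hypothesis of Conjecture \ref{conj.tate}. It is a representation of $\GSp_{2g}$, and we may assume that it is irreducible. Since $\GSp_{2g}$ is split over $\Q$, the isotypic component containing $W$ has the form $W'_\ell$ for a sub-Hodge structure $W'$.

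At an ordinary prime, the Frobenius eigenvalues on $H^1$ can be written as $\alpha_1,\dots,\alpha_g$, $q_v/\alpha_1,\dots,q_v/\alpha_g$, with each $\alpha_j$ a unit at a chosen place above $p$. Their normalized valuations define a cocharacter of $\GSp_{2g}$ conjugate to the Hodge cocharacter. The slopes on $W'_\ell$ are therefore the Hodge slopes of $W'$. The divisibility hypothesis now shows that $W'$ has Hodge coniveau at least $c$.

The Mumford--Tate group of $B$ is $\GSp_{2g}$ by \cite{De82}. For such an abelian variety the generalized Hodge conjecture holds for all powers, by \cite{Haz}. Hence $W\subseteq W'_\ell\subseteq N^cH^i(B^m_{\overline K},\Q_\ell)$.
\end{proof}

\section{$F$-nilpotent versus $F$-injective singularities}

Our goal in this section is to prove Theorems C and D. An operator on a $g$-dimensional space is bijective exactly when its $g$-th exterior power is not nilpotent. The task is to realize that exterior power geometrically with \emph{no other} cohomology present. A symmetric power of a projective variety does not do this, since it also carries the lower exterior powers. We use an affine variety and compact supports instead.

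Fix $V$, $n$ and $D$ as in Theorem D. Call a closed point $s$ \emph{good} if Frobenius is bijective on $H^n(V_s,\cO_{V_s}(-D_s))$.

\begin{lemma}\label{lem.affine}
There are an affine complex variety $Z$ and an integer $a\geq1$ such that $\HH^*(Z)$ is one-dimensional and lies in degree $a$. For general $s$, the same is true of $\HH^*(Z_s)$ if $s$ is good, and $\HH^*(Z_s)=0$ otherwise.
\end{lemma}

\begin{proof}
Put $g=\dim H^n(V,\cO_V(-D))\geq1$. By Kodaira vanishing, $\cO_V(-D)$ has no other cohomology. The same dimensions occur on $V_s$ for general $s$.

Let $U=V\setminus D$ if $n$ is odd, and let $U=(V\setminus D)\times\mathbb G_m$ if $n$ is even. Then $U$ is affine of odd dimension $m$. By Lemma \ref{lem.H}, $\HH^*(U)$ lies in degree $m$ and has dimension $g$. For general $s$, the space $\HH^*(U_s)$ also lies in degree $m$. Its dimension is at most $g$, with equality exactly when $s$ is good.

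Set $Z=U^g/\mathfrak S_g$ and $a=gm$. Since $m$ is odd, Lemma \ref{lem.H}(ii) and (iii) give
\[
\HH^a(Z)\cong\bigwedge\nolimits^g\HH^m(U),\qquad \HH^i(Z)=0\quad(i\neq a).
\]
We may assume that $g!$ is invertible in $A$. Then $Z_s=U_s^g/\mathfrak S_g$, and the same formulas hold for $Z_s$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem.snc}
There are a smooth complex projective variety $P$ of dimension at least two and a connected reduced simple normal crossings divisor $E\subseteq P$ with the following properties.
\begin{itemize}
\item[(i)] The space $\bigoplus_{i\geq1}H^i(E,\cO_E)$ is one-dimensional.
\item[(ii)] For general $s$, Frobenius is bijective on $\bigoplus_{i\geq1}H^i(E_s,\cO_{E_s})$ if $s$ is good, and is zero otherwise.
\end{itemize}
\end{lemma}

\begin{proof}
Embed the variety $Z$ of Lemma \ref{lem.affine} as a closed subvariety of $\A^N$ with $N>\dim Z$. Let $P$ be a smooth projective compactification of $\A^N\setminus Z$ whose boundary $E$ is a simple normal crossings divisor. Since $P$ is rational, $H^i(P,\cO_P)=0$ for $i\geq1$. The same holds on $P_s$ for general $s$.

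By Lemma \ref{lem.H}(iv), we then have $\HH^i(P)=0$ for $i\geq1$. Also $\HH^*(\A^N)=0$. Two applications of Lemma \ref{lem.H}(i) give
\[
\HH^i(E)\cong\HH^{i+1}(\A^N\setminus Z)\cong\HH^i(Z)\qquad(i\geq1),
\]
and likewise for general $s$. Furthermore, the cokernel of $\HH^0(P)\to\HH^0(E)$ is $\HH^1(\A^N\setminus Z)\cong\HH^0(Z)=0$. So $E$ is connected.

Statement (i) now follows from Lemma \ref{lem.H}(iv). Hence the space in (ii) is one-dimensional for general $s$, and Lemma \ref{lem.H}(iv) gives (ii).
\end{proof}

We next contract $E$ to an isolated singular point. The construction is a form of Koll\'ar's \cite{Ko}.

\begin{proposition}\label{prop.contract}
Let $P$ be a smooth complex projective variety of dimension $N\geq2$, and let $E$ be a nonempty connected reduced simple normal crossings divisor on $P$. There are a normal affine variety $X$ of dimension $N$, smooth away from a point $x$, and a log resolution $Y'\to X$, an isomorphism away from $x$, with the following property. The reduced exceptional divisor $E'$ admits a morphism to $E$, and the natural maps
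\[
H^i(E,\cO_E)\to H^i(E',\cO_{E'})\leftarrow H^i(Y',\cO_{Y'})
\]
are isomorphisms for all $i\geq1$. Moreover, $X$ is Du Bois.
\end{proposition}

\begin{proof}
Choose a very ample line bundle $L$ such that $L(E)$ is very ample and $H^i(E,L^j|_E)=0$ for all $i,j\geq1$. Let $f\in H^0(P,\cO_P(E))$ define $E$. Choose a general $h\in H^0(P,L(E))$ with divisor $G$, so that $E+G$ has simple normal crossings.

Let $q\colon T=\Spec_P\bigoplus_{j\geq0}L^j\to P$. Let $t$ be the tautological section of $q^*L^{-1}$, which cuts out the zero section. Both $f$ and $th$ are sections of $q^*\cO_P(E)$, so we may define
\[
Y=\{f=th\}\subseteq T.
\]
The divisor $\{t=0\}$ on $Y$ is a copy of $E$, with conormal bundle $L|_E$.

Over $P\setminus G$, the scheme $Y$ is the graph $t=f/h$. The rest of $Y$ is $q^{-1}(E\cap G)$, which has dimension $N-1$. Thus $Y$ is irreducible of dimension $N$. Over a point of $E\cap G$, the equation of $Y$ in suitable \'etale coordinates is
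\[
x_1\cdots x_k=ty.
\]
This is a normal toric hypersurface, smooth where $t\neq0$. Hence $Y$ is normal with rational singularities, and $Y\setminus E$ is smooth.

The morphism $T\to\Spec\bigoplus_{j\geq0}H^0(P,L^j)$ is proper. It contracts the zero section to the vertex and is an isomorphism elsewhere. Let $Y\to X$ be the Stein factorization of its restriction to $Y$. Then $X$ is normal and affine. The connected divisor $E$ maps to a single point $x$, and $Y\setminus E\cong X\setminus\{x\}$. By the theorem on formal functions and our choice of $L$,
\begin{equation}\label{eq.formal}
H^i(Y,\cO_Y)\xrightarrow{\ \sim\ }H^i(E,\cO_E)\qquad(i\geq1).
\end{equation}

Take a log resolution $\rho\colon Y'\to Y$ of $(Y,E)$ that is an isomorphism away from $E$, and put $E'=\rho^{-1}(E)_{\mathrm{red}}$. By \cite{DuB} there is an exact triangle
\[
\DB{Y}\to R\rho_*\cO_{Y'}\oplus\DB{E}\to R\rho_*\DB{E'}\xrightarrow{+1}.
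\]
Rational singularities are Du Bois \cite{Kov}, so $\cO_Y\cong\DB{Y}\cong R\rho_*\cO_{Y'}$. Since $E$ and $E'$ have simple normal crossings, the triangle gives $\cO_E\cong R\rho_*\cO_{E'}$. Together with \eqref{eq.formal}, this proves the two asserted isomorphisms. The second of them is the criterion for a normal isolated singularity to be Du Bois \cite{St}.
\end{proof}

\begin{theorem}\label{thm.sing}
There is a normal isolated Du Bois singularity $x\in X$, of dimension at least two, with $\sum_i\dim\Gr_F^0H^i_{\{x\}}(X^{\mathrm{an}},\C)=1$, such that the following holds for general $s$. If $s$ is good, then $\cO_{X_s,x_s}$ is $F$-injective and not $F$-nilpotent. Otherwise it is $F$-nilpotent and not $F$-injective.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop.contract} to the pair $(P,E)$ of Lemma \ref{lem.snc}. The assertion about $\Gr_F^0$ follows from Lemma \ref{lem.criterion}(i).

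The isomorphisms in Proposition \ref{prop.contract} persist for general $s$. They commute with Frobenius, because they are induced by morphisms of schemes. By Lemma \ref{lem.criterion}(ii), we obtain a Frobenius-equivariant isomorphism
\[
\bigoplus_iM^i(\cO_{X_s,x_s})\cong\bigoplus_{i\geq1}H^i(E_s,\cO_{E_s}).
\]
This space is one-dimensional. By Lemma \ref{lem.snc}, Frobenius is bijective on it when $s$ is good, and is zero otherwise. The theorem follows from Definition \ref{def.Fnil} and the observation after it.
\end{proof}

\begin{theorem}\label{thm.ST}
Conjecture \ref{conj.ST} holds if and only if Conjecture \ref{conj.weak} holds.
\end{theorem}

\begin{proof}
Assume Conjecture \ref{conj.weak}. Let $x\in X$ be a normal isolated singularity, and take $E$ as in Lemma \ref{lem.criterion}. If the Hodge-theoretic condition holds, then $H^i(E,\cO_E)=0$ for all $i\geq1$. So $X$ has $F$-nilpotent type by Lemma \ref{lem.criterion}(iii).

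Conversely, suppose that $X$ has $F$-nilpotent type. Then Frobenius is nilpotent on $H^i(E_s,\cO_{E_s})$ for $i\geq1$ and general $s$. By \cite[Lemma 4.5]{BST}, Conjecture \ref{conj.weak} makes it bijective on these groups for a dense set of $s$. Hence $H^i(E,\cO_E)=0$ for $i\geq1$, and Lemma \ref{lem.criterion}(i) gives the Hodge-theoretic condition. This proves Conjecture \ref{conj.ST}.

Now assume Conjecture \ref{conj.ST}, and let $V$ be a smooth complex projective variety of dimension $n\geq1$. Choose a smooth divisor $D$ so ample that $H^n(V,\cO_V(-D))\neq0$. Let $x\in X$ be the singularity of Theorem \ref{thm.sing}. By Conjecture \ref{conj.ST}, it does not have $F$-nilpotent type. Thus the closed points $s$ for which $\cO_{X_s,x_s}$ is not $F$-nilpotent are dense. By Theorem \ref{thm.sing}, the good points are dense.

Since $\dim D_s=n-1$, there is a Frobenius-equivariant surjection
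\[
H^n(V_s,\cO_{V_s}(-D_s))\twoheadrightarrow H^n(V_s,\cO_{V_s}).
\]
At a good point, Frobenius is therefore surjective on the finite set $H^n(V_s,\cO_{V_s})$, and so it is bijective. This proves Conjecture \ref{conj.weak}.
\end{proof}

\begin{remark}
The dimension of $X$ in Theorem \ref{thm.sing} grows with $\dim H^n(V,\cO_V(-D))$. For this reason the known cases of Conjecture \ref{conj.ST} give no new cases of Conjecture \ref{conj.weak}.
\end{remark}

The singularities we have constructed are Du Bois, but there is no reason for them to be log canonical. This leaves one natural implication undecided.

\begin{question}
Suppose that every log canonical singularity has dense $F$-pure type. Does Conjecture \ref{conj.weak} follow?
\end{question}

\begin{thebibliography}{De74b}

\bibitem[BBE]{BBE} P.~Berthelot, S.~Bloch and H.~Esnault, \emph{On Witt vector cohomology for singular varieties}, Compos. Math. \textbf{143} (2007).

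\bibitem[BST]{BST} B.~Bhatt, K.~Schwede and S.~Takagi, \emph{The weak ordinarity conjecture and $F$-singularities}, Higher dimensional algebraic geometry, Adv. Stud. Pure Math. \textbf{74} (2017).

\bibitem[BK]{BK} S.~Bloch and K.~Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES \textbf{63} (1986).

\bibitem[De74a]{De74a} P.~Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES \textbf{43} (1974).

\bibitem[De74b]{De74b} P.~Deligne, \emph{Th\'eorie de Hodge. III}, Publ. Math. IH\'ES \textbf{44} (1974).

\bibitem[De82]{De82} P.~Deligne, \emph{Hodge cycles on abelian varieties}, Lecture Notes in Math. \textbf{900}, Springer, 1982.

\bibitem[DW]{DW} B.~Dirks and J.~Witaszek, \emph{$F$-nilpotence and Hodge filtrations beyond isolated singularities}, arXiv:2609.07804.

\bibitem[DuB]{DuB} P.~Du Bois, \emph{Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere}, Bull. Soc. Math. France \textbf{109} (1981).

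\bibitem[Ek]{Ek} T.~Ekedahl, \emph{On the multiplicative properties of the de Rham--Witt complex. II}, Ark. Mat. \textbf{23} (1985).

\bibitem[Gr68]{Gr68} A.~Grothendieck, \emph{Le groupe de Brauer. III}, Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968.

\bibitem[Gr69]{Gr69} A.~Grothendieck, \emph{Hodge's general conjecture is false for trivial reasons}, Topology \textbf{8} (1969).

\bibitem[Ha]{Ha} N.~Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. \textbf{120} (1998).

\bibitem[Haz]{Haz} F.~Hazama, \emph{The generalized Hodge conjecture for stably nondegenerate abelian varieties}, Compositio Math. \textbf{93} (1994).

\bibitem[Jo]{Jo} K.~Joshi, \emph{On primes of ordinary and Hodge--Witt reduction}, preprint, 2016.

\bibitem[KM]{KM} N.~Katz and W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. \textbf{23} (1974).

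\bibitem[Ko]{Ko} J.~Koll\'ar, \emph{Links of complex analytic singularities}, Surv. Differ. Geom. \textbf{18} (2013).

\bibitem[Kov]{Kov} S.~Kov\'acs, \emph{Rational, log canonical, Du Bois singularities: on the conjectures of Koll\'ar and Steenbrink}, Compositio Math. \textbf{118} (1999).

\bibitem[Ma]{Ma} B.~Mazur, \emph{Frobenius and the Hodge filtration (estimates)}, Ann. of Math. \textbf{98} (1973).

\bibitem[MS97]{MS97} V.~B.~Mehta and V.~Srinivas, \emph{A characterization of rational singularities}, Asian J. Math. \textbf{1} (1997).

\bibitem[MS11]{MS11} M.~Musta\c{t}\u{a} and V.~Srinivas, \emph{Ordinary varieties and the comparison between multiplier ideals and test ideals}, Nagoya Math. J. \textbf{204} (2011).

\bibitem[Og]{Og} A.~Ogus, \emph{Hodge cycles and crystalline cohomology}, Lecture Notes in Math. \textbf{900}, Springer, 1982.

\bibitem[ST]{ST} V.~Srinivas and S.~Takagi, \emph{Nilpotence of Frobenius action and the Hodge filtration on local cohomology}, Adv. Math. \textbf{305} (2017).

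\bibitem[St]{St} J.~H.~M.~Steenbrink, \emph{Mixed Hodge structures associated with isolated singularities}, Proc. Sympos. Pure Math. \textbf{40}, Part 2, 1983.

\bibitem[Ta]{Ta} S.~Takagi, \emph{Adjoint ideals and a correspondence between log canonicity and $F$-purity}, Algebra Number Theory \textbf{7} (2013).

\end{thebibliography}

\end{document}
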